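\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inr}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\def\proof{\noindent{\bf Proof.}\ \ }
\def\endproof{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\begin{document}
\title{Quadratic processes and random embeddings\\ under finitely many subgaussian moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a random vector in $\R^n$ whose marginals have subgaussian moments only up to order $p$. We show that for every $V\subset\R^n$, one geometric parameter $w_p(V)$ takes over the role of the gaussian mean width in the estimates on quadratic and multiplier processes and in Chevet's inequality. For every $V\subset S^{n-1}$ and $p\geq4$, the number of rows needed to embed $V$ is, in the worst case, equivalent to $w_p(V)^{2p/(p-2)}$. In particular, $\log n$ moments give the restricted isometry property with the optimal number of rows.
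\end{abstract}

\section{Introduction}
Many problems in statistics, signal recovery and convex geometry depend on how a random matrix with independent rows acts on a given set.

Let $X_1,\dots,X_N$ be independent copies of a random vector $X\in\R^n$, let $\Gamma$ be the matrix with these rows, and let $V\subset\R^n$ be bounded. The distortion that $\Gamma$ causes on $V$ is measured by the \emph{quadratic process}
$$
\cQ_N(V)=\sup_{v\in V}\Bigl|\frac1N\sum_{i=1}^N\inr{X_i,v}^2-\E\inr{X,v}^2\Bigr|.
$$
Write $|\cdot|$ for the Euclidean norm and $G$ for a standard gaussian vector, and put
$$
h_V(x)=\sup_{v\in V}|\inr{x,v}|,\qquad d_2(V)=\sup_{v\in V}|v|,\qquad \ell_*(V)=\E h_V(G).
$$
The benchmark estimate originates in \cite{KM,MPT}; for this form see \cite{Dir,M2}.

\begin{Theorem}\label{thm:known}
If $X$ is isotropic and $L$-subgaussian, then
\begin{equation}\label{eq:gauss}
\E\cQ_N(V)\lesssim L^2\Bigl(d_2(V)\frac{\ell_*(V)}{\sqrt N}+\frac{\ell_*^2(V)}{N}\Bigr).
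\end{equation}
\end{Theorem}

Under the same assumption, $\ell_*(V)$ controls multiplier processes \cite{M2} and, through Chevet's inequality \cite[Theorem 8.7.1]{Ver}, operator norms of $\Gamma$. These results are proved by chaining, which uses moments of very high order.

Mendelson \cite{M} asked how many moments are really needed. He showed that for multiplier processes $\sim\log n$ moments of the coordinates suffice, provided that $h_V$ is essentially invariant under permutations and sign changes. His argument does not apply to $\cQ_N(V)$, where the multiplier $\inr{X_i,v}$ changes with $v$.

For the quadratic process, sharp results under weak moment assumptions are known when $V$ is the whole sphere \cite{MP,Tik}. For sparse vectors, $\log n$ moments suffice for the one-sided estimates behind basis pursuit \cite{LM}. Two-sided estimates are known for heavy-tailed matrices with independent \emph{columns} \cite{GLPT,BM}, with a logarithmic loss on general sets. For rows sampled from a flat orthogonal matrix, the restricted isometry property holds with $s\log(2s)\log(en/s)$ rows \cite{BIK}, and the extra logarithm cannot be removed in general \cite{BLLMR}. Finally, $\ell_*(V)$ is not the right parameter for arbitrary sets and heavy-tailed rows, even for lower estimates \cite{Fu,Zhao}.

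\begin{Question}\label{qu}
Suppose that the marginals of $X$ have subgaussian moments up to order $p$. Given an arbitrary set $V$, what replaces $\ell_*(V)$? If $p$ moments force a gaussian behaviour of the linear process $v\to\inr{X,v}$ on $V$, do they also force \eqref{eq:gauss}?
\end{Question}

As in \cite{M}, set $\|Z\|_{(p)}=\sup_{1\leq q\leq p}\|Z\|_{L_q}/\sqrt q$.

\begin{Definition}
For a real $p\geq2$, let $\cP_p$ be the class of random vectors $Y$ such that $\|\inr{Y,t}\|_{(p)}\leq1$ for every unit vector $t$. Put
$$
w_p(V)=\sup_{Y\in\cP_p}\E h_V(Y).
$$
\end{Definition}

Both $G$ and the constant unit vectors belong to $\cP_p$, so $w_p(V)\geq\max\{\ell_*(V),d_2(V)\}$. The definition involves one vector and no sample. It has a purely geometric equivalent. For a probability measure $\nu$ on $S^{n-1}$, let $\|x\|_\nu$ be the $(p)$-norm of the function $t\to\inr{x,t}$ on $(S^{n-1},\nu)$. By Lemma \ref{lem:pietsch} below,
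\begin{equation}\label{eq:geom}
w_p(V)\sim\inf\{a:\ h_V\leq a\|\cdot\|_\nu\ \text{ for some }\nu\}.
\end{equation}

Our main result answers Question \ref{qu}.

\begin{Theorem}\label{thm:main}
Let $p\geq4$, assume that $X/L\in\cP_p$, and let $V\subset\R^n$ be bounded.
\begin{description}
\item{(1)} With $\lambda=N^{1/p}$,
$$
\E\cQ_N(V)\lesssim L^2\Bigl(d_2(V)\frac{\lambda w_p(V)}{\sqrt N}+\frac{\lambda^2w_p^2(V)}{N}\Bigr).
$$
If $p\geq\max\{8,\log n\}$, this holds with $\lambda=1$ for every $N$.
\item{(2)} Let $q_0>2$ and assume that $p\geq q_1=2q_0/(q_0-2)$. If $\xi\in L_{q_0}$ and $(X_i,\xi_i)$ are independent copies of $(X,\xi)$, then
$$
\E\sup_{v\in V}\Bigl|\frac1{\sqrt N}\sum_{i=1}^N\bigl(\xi_i\inr{X_i,v}-\E\xi\inr{X,v}\bigr)\Bigr|\lesssim\sqrt{q_1}\,L\|\xi\|_{L_{q_0}}w_p(V).
$$
\item{(3)} If $X$ is centred and $p\geq4+\log N$, then for every bounded $U\subset\R^N$,
$$
\E\sup_{a\in U,\ v\in V}|\inr{\Gamma v,a}|\lesssim L\bigl(d_2(U)w_p(V)+d_2(V)\ell_*(U)\bigr).
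$$
\end{description}
\end{Theorem}

Thus, once $p\gtrsim\log n$, any number of moments that suffices for the linear process on $V$ suffices for \eqref{eq:gauss}. Part (2) is essentially within reach of the method of \cite{M}. The substance of the theorem lies in (1) and (3).

The case $N=1$ shows that $w_p(V)$ cannot be replaced by a smaller parameter in (2) or (3). Part (1), including the factor $N^{1/p}$, gives the correct number of rows for \emph{every} set and every $p\geq 4$.

\begin{Theorem}\label{thm:sharp}
There are absolute constants $c_1,c_2>0$ such that for every $p\geq4$ and $V\subset S^{n-1}$ the following holds.
\begin{description}
\item{$\bullet$} If $N\geq c_1w_p(V)^{2p/(p-2)}$, then $Pr(\cQ_N(V)\leq1/2)\geq0.9$ for every isotropic $X$ with $X/2\in\cP_p$.
\item{$\bullet$} If $N\leq c_2w_p(V)^{2p/(p-2)}$, there is an isotropic $X$ with $X/2\in\cP_p$ for which $Pr(\cQ_N(V)\leq1/2)\leq0.7$.
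\end{description}
\end{Theorem}

One outcome, presented in Section \ref{sec:sparse}, is that $\log n$ moments imply \eqref{eq:gauss} for every set that is invariant under permutations and sign changes. In particular, they imply the restricted isometry property with $\sim\delta^{-2}s\log(en/s)$ rows. More generally, with $p$ moments the threshold for that property is of order
$$
n^{2/(p-2)}\,s\,\min\{p,\log(en/s)\}.
$$
We assume moment bounds on all the marginals, whereas the multiplier theorem of \cite{M} needs them only for the coordinates. By \cite{BLLMR}, bounds on the coordinates do not suffice for \eqref{eq:gauss}.

\vskip0.3cm
With $p$ moments, the failure probability for a single $v$ is far too large for a union bound over a net of $V$. We take the union bound over combinations of the \emph{rows} instead. Rows are added one at a time, and the partial sum is measured by a convex potential: the worst expected value of $h_V$ after the remaining steps. A concentration inequality for convex functions, valid under $p$ moments, controls each step. The result is a description of $\Gamma V$ (Theorem \ref{thm:structure}), from which (1) and (3) are derived.

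Several ingredients have predecessors. The equivalence \eqref{eq:geom} is an Orlicz version of Pietsch's domination theorem \cite{Pie}; see \cite{LN} for the link between summing norms and weak moments. Projections of dimension $p$ were used to compare weak and strong moments in \cite{AG}. For $p=\infty$ our concentration inequality follows from van Handel's comparison theorem \cite{vH}. The potential is a Bellman function in the spirit of Burkholder \cite{Bur}. The use of one potential across all amplitudes, followed by a count of the possible histories, also appears in \cite{BIK}, for bounded entries.

\vskip0.3cm
A few conventions. The letters $c,c_0,c_1,\dots$ denote positive absolute constants, and $\lesssim$, $\sim$ hide such constants. We write $(x_j^*)$ for the non-increasing rearrangement of $(|x_j|)$, $\|x\|_q$ for the $\ell_q$ norm, $B_q^n$ for its unit ball, and $\|\cdot\|_K$ for the gauge of $K$. The $\eps_i$ are independent random signs and $g$ is a standard gaussian variable. Besides symmetrization and Khintchine's inequality, we use three classical facts \cite{LT,Tal,Ver}:
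\begin{description}
\item{(a)} A $\rho$-separated subset of $V$ has cardinality at most $\exp(c\ell_*^2(V)/\rho^2)$.
\item{(b)} A convex $D$-Lipschitz function $S$ of $(\eps_i)$ satisfies $Pr(|S-\E S|>uD)\leq 2e^{-cu^2}$.
\item{(c)} If $0\in U$ and $U$ is finite, there are $U_s\subset U$ with $U_0=\{0\}$, $|U_s|\leq2^{2^s}$ and $U_s=U$ for large $s$, such that $\sup_{a\in U}\sum_s2^{s/2}{\rm dist}(a,U_s)\lesssim\ell_*(U)$.
\end{description}

\section{Proof of Theorem \ref{thm:main}}
By homogeneity we take $L=1$ and assume that $V\neq\{0\}$. Replacing $V$ by its closed, symmetric convex hull does not change $h_V$, so we may also assume that $V$ is closed, convex and symmetric.

\subsection{Concentration under $p$ moments}
Let $J=\{p,p-1,p-2,\dots\}\cap[1,p]$ and $\psi(y)=\sum_{q\in J}(|y|/2\sqrt q)^q$. Every $q\in[1,p]$ has an element of $J$ in $[q,2q]$, and $\psi$ is convex with $\psi(0)=0$. Hence
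\begin{equation}\label{eq:psi}
\E\psi(Z)\leq\|Z\|_{(p)}\ \text{ if }\ \|Z\|_{(p)}\leq1,\qquad\text{and}\qquad\|Z\|_{(p)}\leq3\max\{1,\E\psi(Z)\}.
\end{equation}

\begin{Lemma}\label{lem:pietsch}
Let $\pi(V)$ be the infimum in \eqref{eq:geom}. Let $\underline w(V)$ be the supremum of all $a$ for which some $Y\in\cP_p$ satisfies $h_V(Y)\geq a$ almost surely. Then
$$
w_p(V)\leq6\pi(V)\leq18\underline w(V)\leq18w_p(V).
$$
\end{Lemma}

\proof By \eqref{eq:psi} and Fubini's theorem, $\E\|Y\|_\nu\leq6$ for every $Y\in\cP_p$ and every $\nu$. This proves the first inequality, and the last one is obvious.

Let $a>3\underline w(V)$ and $S=\{h_V=a\}$. If $Y$ takes finitely many values in $S$, then $Y/3\notin\cP_p$, so $\E\psi(\inr{Y,t})>1$ for some $t\in S^{n-1}$. Thus the convex hull of the functions $\psi(\inr{x,\cdot})$, $x\in S$, is disjoint from the open convex set $\{f\in C(S^{n-1}):\max f<1\}$. The Hahn--Banach theorem gives a probability measure $\nu$ with $\int\psi(\inr{x,t})d\nu(t)\geq1$ for all $x\in S$. By \eqref{eq:psi}, $\|x\|_\nu\geq1$ on $S$, that is, $h_V\leq a\|\cdot\|_\nu$.
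\endproof

The next lemma says that the large deviations of $X$ may be charged to a Euclidean ball.

\begin{Lemma}\label{lem:enlarge}
Let $K\subset\R^n$ be closed, convex and symmetric, and assume that $\E\|Y\|_K\leq1$ for every $Y\in\cP_p$. Then for $X\in\cP_p$ and $2\leq r\leq p$,
$$
\bigl\|\,\|X\|_{K+\sqrt rB_2^n}\bigr\|_{L_r}\lesssim1.
$$
\end{Lemma}

\proof We have $\|\cdot\|_K=h_{K^\circ}$, so Lemma \ref{lem:pietsch} provides $\nu$ with $\|\cdot\|_K\leq4\|\cdot\|_\nu$. Let $k=\lceil r\rceil$, let $t_1,\dots,t_k$ be independent with law $\nu$, and let $P_j$ be the orthogonal projection onto ${\rm span}(t_1,\dots,t_j)$, with $P_0=0$. Define
$$
A_1(x)=\frac{e^3}{\sqrt r}\bigl(\E|P_kx|^r\bigr)^{1/r},\qquad A_2(x)=\sup_{r\leq q\leq p}\frac{\|\inr{x,\cdot}\|_{L_q(\nu)}}{\sqrt q}.
$$
For fixed $t_1,\dots,t_k$, a $1/2$-net of the unit sphere of their span gives $\||P_kX|\|_{L_r}\leq2\cdot5^{k/r}\sqrt r$. Also, $(A_2(x)/2\sqrt2)^r\leq1+\int\psi(\inr{x,t})d\nu$. Therefore $A_1(X)$ and $A_2(X)$ are bounded in $L_r$ by an absolute constant. It remains to show that $x\in cA(K+\sqrt rB_2^n)$ whenever $A>\max\{A_1(x),A_2(x)\}$.

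We claim that there is $y$ with $|y|\leq A\sqrt r$ for which $\zeta(t)=\inr{x-y,t}/A$ satisfies
\begin{equation}\label{eq:trunc}
\int\exp(\min\{\zeta^2,r\})\,d\nu\leq e^2.
\end{equation}
Suppose not. Put $y_j=P_jx$ and $\eta_j=\min\{\inr{x-y_{j-1},t_j}^2/A^2,r\}$. Since $\inr{x-y_{j-1},t_j}=\inr{y_j-y_{j-1},t_j}$, we have $A^2\eta_j\leq|y_j|^2-|y_{j-1}|^2$. Let $\sigma$ be the first $j$ with $|y_j|>A\sqrt r$, or $k$ if there is none. As \eqref{eq:trunc} fails for every $y$ in $A\sqrt rB_2^n$,
$$
M_j=\exp\Bigl(\sum_{l\leq\min\{j,\sigma\}}(\eta_l-2)\Bigr)
$$
is a submartingale. Always $M_k\leq e^{2r}$, and $M_k\leq e^{-r}$ when $|y_k|\leq A\sqrt r$. Hence $1\leq e^{-r}+e^{2r}Pr(|y_k|>A\sqrt r)$, and this probability is at least $e^{-3r}$. It follows that $A_1(x)\geq A$, a contradiction.

For $r\leq q\leq p$ we have $\|\zeta\|_{L_q(\nu)}\leq\sqrt q+\sqrt r\leq2\sqrt q$. Let $1\leq q\leq r$. By \eqref{eq:trunc}, the part of $\zeta$ on $\{\zeta^2\leq r\}$ has $L_q$ norm at most $c\sqrt q$, and $\nu(\zeta^2>r)\leq e^{2-r}$. By H\"older's inequality, the remaining part has $L_q$ norm at most
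$$
2\sqrt r\,e^{(2-r)(1/q-1/r)}\leq2e^3\sqrt r\,e^{-r/q}\leq2e^3\sqrt q.
$$
Thus $\|x-y\|_K\leq4\|x-y\|_\nu\lesssim A$.
\endproof

Taking $K=\{h_V\leq w_p(V)\}$, we obtain for $X\in\cP_p$ and $2\leq r\leq p$
\begin{equation}\label{eq:weakstrong}
\|h_V(X)\|_{L_r}\lesssim w_p(V)+\sqrt r\,d_2(V).
\end{equation}
We also need a version for convex functions, with no constant in front of the mean. Set
$$
M(F)=\sup\{\E F(Y):\ Y\in\cP_p\text{ is symmetric}\}.
$$

\begin{Lemma}\label{lem:convex}
There is an absolute constant $c_0\geq1$ such that the following holds. Let $F$ be convex and $D$-Lipschitz, $X\in\cP_p$, $2\leq r\leq p$ and $u>0$. With probability at least $1-u^{-r}$,
$$
F(\theta X)\leq M(F)+c_0u\theta D\sqrt r\qquad\text{for all }\ 0\leq\theta\leq1/(c_0u).
$$
\end{Lemma}

\proof Since $F(0)\leq M(F)$, by convexity it suffices to treat $\theta=1/(c_0u)$. We may assume that $F(0)=0$. Fix $M'>M(F)\geq0$ and a subgradient $v_0$ of $F$ at $0$, so that $|v_0|\leq D$. The function $F(x)+F(-x)$ is convex, nonnegative and vanishes at $0$. Hence $K=\{x:F(x)+F(-x)\leq M'\}$ satisfies $\|x\|_K\leq1+(F(x)+F(-x))/M'$, and $\E\|Y\|_K\leq3$ for all $Y\in\cP_p$.

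Apply Lemma \ref{lem:enlarge} to $3K$ and use Markov's inequality twice. If $c_0$ is large enough, then with probability at least $1-2(2u)^{-r}\geq1-u^{-r}$,
$$
\theta X=x+y,\quad x\in K,\quad|y|\leq\sqrt r/3,\quad|\inr{v_0,\theta X}|\leq D\sqrt r/3.
$$
On this event $F(x)\leq M'-F(-x)\leq M'+\inr{v_0,x}\leq M'+2D\sqrt r/3$, so $F(\theta X)\leq M'+D\sqrt r$. Now let $M'$ decrease to $M(F)$.
\endproof

\subsection{The potential}

\begin{Lemma}\label{lem:compare}
There is an absolute constant $\kappa\in(0,1)$ such that if $q\geq2$, $Z$ is symmetric and $\|Z\|_{(q)}\leq\kappa$, then $\E|x+Z|^q\leq\E|x+g|^q$ for every $x\in\R$.
\end{Lemma}

\proof Choose $\kappa$ so that $4\E|Z|^\gamma\leq\E|g|^\gamma$ for $2\leq\gamma\leq q$. The case $q=2$ is clear. Otherwise write $q=2m+\beta$ with an integer $m\geq1$ and $0<\beta\leq2$, and put $f_q(y)=(|x+y|^q+|x-y|^q)/2$. Then $f_q''=q(q-1)f_{q-2}$ and
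$$
\tfrac14(|x|^\beta+|y|^\beta)\leq f_\beta(y)\leq|x|^\beta+|y|^\beta.
$$
Integrating $2m$ times gives $P+R/4\leq f_q\leq P+R$, where
$$
P(y)=\sum_{k<m}\binom q{2k}|x|^{q-2k}y^{2k},\qquad R(y)=\binom q{2m}|x|^\beta y^{2m}+|y|^q.
$$
Since $\E P(Z)\leq\E P(g)$ and $\E R(Z)\leq\E R(g)/4$, the claim follows.
\endproof

Replacing the summands by gaussians one at a time, we see that
\begin{equation}\label{eq:indep}
\kappa(Z_1,\dots,Z_N)\in\cP_p\quad\text{if the $Z_i$ are independent and symmetric, and }\|Z_i\|_{(p)}\leq1.
\end{equation}

For $\tau\geq0$, let $\cH_\tau$ be the class of random vectors $Y\in\R^n$ such that
$$
\E|x+\inr{Y,t}|^q\leq\E|x+\sqrt\tau g|^q\qquad\text{for all }x\in\R,\ t\in S^{n-1},\ 2\leq q\leq p,
$$
and define
$$
\Phi_\tau(z)=\sup_{Y\in\cH_\tau}\E h_V(z+Y).
$$

\begin{Lemma}\label{lem:pot}
The function $\Phi_\tau$ is convex and $d_2(V)$-Lipschitz, $\Phi_\tau\geq h_V$, and $\Phi_1(0)\leq w_p(V)$. If $\alpha\in\R$ and $Y\in\cP_p$ is symmetric, then
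$$
\E\Phi_\tau(z+\kappa\alpha Y)\leq\Phi_{\tau+\alpha^2}(z).
$$
\end{Lemma}

\proof The first assertions follow from the definition, because $0\in\cH_\tau$ and $\cH_1\subset\cP_p$. By Lemma \ref{lem:compare}, $Y_1=\kappa\alpha Y\in\cH_{\alpha^2}$. Choose $Y_2$ whose conditional law given $Y_1$ belongs to $\cH_\tau$ and almost attains $\Phi_\tau(z+Y_1)$. By the Lipschitz property, countably many laws suffice, so this choice can be made measurable. Replacing first $\inr{Y_2,t}$ and then $\inr{Y_1,t}$ by independent gaussians shows that $Y_1+Y_2\in\cH_{\tau+\alpha^2}$, which proves the claim.
\endproof

\subsection{The structure of $\Gamma V$}
For $1\leq j\leq N$ put
$$
r_j=\min\{p,\,4+\log(N/j)\},\qquad b_j=(N/j)^{1/p}\sqrt{r_j}.
$$
The following is the heart of the proof.

\begin{Theorem}\label{thm:structure}
Let $p\geq4$ and $X\in\cP_p$. For every bounded $V$ there is a random variable $\Xi\geq1$ with $Pr(\Xi>cu)\leq u^{-r_1}$ for $u\geq1$, such that for all $a\in\R^N$,
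\begin{equation}\label{eq:structure}
h_V\Bigl(\sum_{i=1}^Na_iX_i\Bigr)\leq\Xi\Bigl(N^{1/p}w_p(V)|a|+d_2(V)\sum_{j=1}^Na_j^*b_j\Bigr).
\end{equation}
Equivalently, $\Gamma V\subset\Xi\bigl(N^{1/p}w_p(V)B_2^N+d_2(V)\Pi\bigr)$, where $\Pi$ is the convex hull of the signed permutations of $b$.
\end{Theorem}

\proof The two forms are equivalent by comparing support functions. Assume that $d_2(V)=1$, fix $u\geq1$, and set
$$
u_0=10^4u,\qquad R=c_0u_0N^{1/p}/\kappa.
$$

\emph{Step 1: weights.} Let $\mathcal A$ be the set of non-increasing $a\in B_2^N$ with $a_l\in\{1,1/2,\dots,2^{-l}\}$ for every $l$. It suffices to prove that with probability at least $1-u^{-r_1}$,
\begin{equation}\label{eq:goal}
\sum_la_l(\Gamma v)_l^*\leq2Rw_p(V)+2c_0u_0\sum_la_lb_l\qquad\text{for all }a\in\mathcal A,\ v\in V.
\end{equation}
Indeed, let $a'$ be a nonnegative, non-increasing unit vector. Round $a_l'/2$ down to a power of $2$ (leaving zeros unchanged) and take the maximum with $2^{-l}$. This gives $a\in\mathcal A$ with $a'_l/4\leq a_l\leq a_l'+2^{-l}$. The extra term $\sum2^{-l}b_l\leq b_1$ is harmless. Since $p\geq4$ and $r_1\leq r_l+\log l\leq r_ll^{1/4}$, we have $b_l\geq b_1/\sqrt l$, and therefore $\sum a_l'b_l\geq b_1\sum a_l'/\sqrt l\geq b_1$.

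\emph{Step 2: moves.} Given $a\in\mathcal A$ and integers $0\leq k\leq k'\leq N$, put
$$
\tau_k=1-\sum_{l\leq k}a_l^2,\qquad\beta(k,k')=\sum_{k<l\leq k'}a_l.
$$
Say that $x\in\R^n$ \emph{can move $k$ to $k'$ at $z$} if
\begin{equation}\label{eq:move}
\Phi_{\tau_{k'}}\Bigl(z+\frac{\beta(k,k')}Rx\Bigr)\leq\Phi_{\tau_k}(z)+\frac{c_0u_0}R\sum_{k<l\leq k'}a_lb_l.
\end{equation}
This always holds when $k'=k$, and it involves only $a_1,\dots,a_{k'}$. We claim that for fixed $z$, a fixed sign $\sigma$, and $k<k'\leq j$,
\begin{equation}\label{eq:fail}
Pr(\sigma X\text{ cannot move $k$ to $k'$ at }z)\leq\frac jN\Bigl(\frac{e\sqrt{k'-k}}{u_0}\Bigr)^{r_j}.
\end{equation}
Let $\alpha^2=\tau_k-\tau_{k'}$ and $F(x)=\Phi_{\tau_{k'}}(z+\kappa\alpha x)$. By Lemma \ref{lem:pot}, $F$ is convex and $\kappa\alpha$-Lipschitz, and $M(F)\leq\Phi_{\tau_k}(z)$. Apply Lemma \ref{lem:convex} to $\sigma X$ with $r=r_j$, with
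$$
u'=\frac{u_0(N/j)^{1/p}}{\sqrt{k'-k}}\ \text{ in place of }u,\qquad\text{and}\qquad\theta=\frac{\beta(k,k')}{\kappa\alpha R}.
$$
Since $\beta(k,k')\leq\alpha\sqrt{k'-k}$, we have $\theta\leq1/(c_0u')$. The error term in the lemma is at most $c_0u_0b_j\beta(k,k')/R$, and $b_j\leq b_l$ for $l\leq k'$. So \eqref{eq:move} fails with probability at most $(u')^{-r_j}$. Finally, $(N/j)^{-r_j/p}\leq e^{r_j}j/N$ for either value in the definition of $r_j$, which proves \eqref{eq:fail}.

\emph{Step 3: obstructions.} Divide the positive integers into the blocks $\{1\},\{2,3\},\{4,\dots,7\},\dots$. A \emph{record of length $j\leq N$} consists of
\begin{description}
\item{$\bullet$} the first $j$ coordinates of some $a\in\mathcal A$, and signs $\sigma_1,\dots,\sigma_j$;
\item{$\bullet$} distinct indices $i_1,\dots,i_j\in\{1,\dots,N\}$ such that $l\to i_l$ increases on each block;
\item{$\bullet$} integers $0=k_0\leq k_1\leq\dots\leq k_j<j$.
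\end{description}
There are at most $4^j$ choices for the weights, $2^j$ for the signs and $4^j$ for the integers. The indices are determined by their set and its division into blocks. Choosing the blocks from last to first gives at most $\binom Nj2^{3j}$ possibilities. Hence there are at most $(256eN/j)^j$ records of length $j$.

Given a record, define
\begin{equation}\label{eq:z}
z_0=0,\qquad z_l=z_{l-1}+\frac{\beta(k_{l-1},k_l)}R\sigma_lX_{i_l}.
\end{equation}
Call the record an \emph{obstruction} if for every $l\leq j$, the vector $\sigma_lX_{i_l}$ cannot move $k_{l-1}$ to $k_l+1$ at $z_{l-1}$. Note that $X_{i_l}$ is independent of $X_{i_1},\dots,X_{i_{l-1}}$, which determine $z_{l-1}$. The numbers $k_l+1-k_{l-1}$ have sum at most $2j$, so their product is at most $2^j$. By \eqref{eq:fail} and successive conditioning, a fixed record is an obstruction with probability at most $(j/N)^j(e\sqrt2/u_0)^{jr_j}$. As $jr_j\geq\max\{j,r_1\}$, the probability that an obstruction exists is at most
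$$
u^{-r_1}\sum_{j\geq1}\bigl(256\sqrt2\,e^2\,10^{-4}\bigr)^j\leq u^{-r_1}.
$$

\emph{Step 4: conclusion.} Assume that there is no obstruction. Fix $a\in\mathcal A$ and $v\in V$, and put $f=\Gamma v$, with $f_l^*=0$ for $l>N$. List the indices in non-increasing order of $|f_i|$, and then rearrange each block of the list in increasing order of the indices. The resulting list $i_1,\dots,i_N$ satisfies $|f_{i_l}|\geq f^*_{2l-1}$. Let $\sigma_l\in\{-1,1\}$ be the sign of $f_{i_l}$.

Starting from $k_0=0$, let $k_l$ be the \emph{largest} integer in $[k_{l-1},N]$ to which $\sigma_lX_{i_l}$ can move $k_{l-1}$ at $z_{l-1}$, and define $z_l$ by \eqref{eq:z}. If $k_j<j$ for some $j$, the first $j$ steps form an obstruction. Therefore $k_j\geq j$ for all $j$, and $k_N=N$. Summing \eqref{eq:move},
$$
R\inr{z_N,v}\leq R\Phi_{\tau_N}(z_N)\leq Rw_p(V)+c_0u_0\sum_la_lb_l.
$$
On the other hand, if $k_{j-1}<l\leq k_j$ then $l\geq j$, so $|f_{i_j}|\geq f^*_{2l-1}$. Thus
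$$
R\inr{z_N,v}=\sum_j\beta(k_{j-1},k_j)|f_{i_j}|\geq\sum_la_lf^*_{2l-1}\geq\frac12\sum_la_lf_l^*,
$$
which proves \eqref{eq:goal}.
\endproof

\subsection{Multiplier and quadratic processes}
The next lemma is a version of Lemma 2.2 in \cite{M} that is uniform in the multipliers.

\begin{Lemma}\label{lem:mult}
Let $X\in\cP_p$, $1/q_0+1/q_1=1/2$ and $2<q_1\leq p$. Put
$$
\cM=\sup_{\xi\in B_{q_0}^N}\E_\eps h_V\Bigl(\sum_{i=1}^N\eps_i\xi_iX_i\Bigr).
$$
Then $\|\cM\|_{L_r}\lesssim\sqrt{q_1}N^{1/q_1}(w_p(V)+\sqrt r\,d_2(V))$ for $2\leq r\leq p$.
\end{Lemma}

\proof Let $\xi$ be a measurable function of $X_1,\dots,X_N$ that attains at least half of the supremum, and put $Z=\sum\eps_i\xi_iX_i$. Fix $t\in S^{n-1}$ and $2\leq q\leq p$, and let $x=(\inr{X_i,t})_{i=1}^N$. By \eqref{eq:indep}, $\kappa x$ belongs to $\cP_p$ once its coordinates are multiplied by independent signs. Lemma \ref{lem:enlarge} applies in $\R^N$ to $K=\sqrt{q_1}N^{1/q_1}B_{q_1}^N$, which is invariant under sign changes. Hence $x=x'+x''$, where
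$$
|x'|\leq\Theta\sqrt q,\qquad\|x''\|_{q_1}\leq\Theta\sqrt{q_1}N^{1/q_1},\qquad\|\Theta\|_{L_q}\lesssim1.
$$
By the inequalities of Khintchine and H\"older, and since $|\xi|\leq N^{1/q_1}$,
$$
(\E_\eps|\inr{Z,t}|^q)^{1/q}\leq|\xi||x'|+\sqrt q\|\xi\|_{q_0}\|x''\|_{q_1}\leq2\Theta\sqrt{qq_1}N^{1/q_1}.
$$
Thus $cZ/(\sqrt{q_1}N^{1/q_1})\in\cP_p$. The claim follows from \eqref{eq:weakstrong} and Jensen's inequality.
\endproof

\noindent{\bf Proof of part (2).} By symmetrization, the expectation in question is at most $2N^{-1/2}\E\bigl(\|(\xi_i)\|_{q_0}\cM\bigr)$. The $L_2$ norm of $\|(\xi_i)\|_{q_0}$ is at most $N^{1/q_0}\|\xi\|_{L_{q_0}}$. Apply the Cauchy--Schwarz inequality and Lemma \ref{lem:mult} with $r=2$.
\endproof

\noindent{\bf Proof of part (1).} We prove a little more. Let $1\leq q\leq r_1/4$ and set $d=d_2(V)$, $w=w_p(V)+\sqrt q\,d$ and $W=\lambda w$. We show that
\begin{equation}\label{eq:moments}
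\|\cQ_N(V)\|_{L_q}\lesssim\frac{dW}{\sqrt N}+\frac{W^2}N
\end{equation}
in two cases: for $\lambda=N^{1/p}$, and for $\lambda=1$ when $p\geq8$ and $N\geq n^4$. This suffices, since $N^{1/p}\leq e^4$ when $p\geq\log n$ and $N<n^4$.

Let $\rho_l=2^{-l}d$, $V_l=4V\cap3\rho_lB_2^n$ and $\mathcal B=\sqrt NB_2^N\cap\sqrt\lambda N^{1/4}B_4^N$. For each $l\geq0$ there is a random variable $\Xi_l\geq1$ such that
\begin{equation}\label{eq:incl}
\Gamma V_l\subset\Xi_l(WB_2^N+\rho_l\mathcal B),\qquad\|\Xi_l\|_{L_{2q}}\lesssim1.
\end{equation}
In the first case this is Theorem \ref{thm:structure} for $V_l$. Indeed, $p\geq4$ gives $|b|\lesssim\sqrt N$ and $\sum b_j^4\leq N^{2/p}\sum(N/j)^{1/2}r_j^2\lesssim\lambda^2N$. In the second case, apply Theorem \ref{thm:structure} to $B_2^n$. Then $N^{1/p}w_p(B_2^n)\leq N^{1/8}\sqrt{2n}\lesssim N^{1/4}$ and $\sum b_j^4\lesssim N$, so $\Gamma B_2^n\subset c\,\Xi\mathcal B$.

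Let $m\geq0$ be the first integer with $\rho_m\sqrt N\leq W$. Put $T_0=\{0\}$, and for $l\geq1$ let $T_l$ be a maximal $\rho_l$-separated subset of $V$. By (a), $\log|T_l|\lesssim(w/\rho_l)^2$. For $v\in V$, let $v_l$ be the difference between $v$ and a nearest point of $T_l$. With $B(x,y)=\sum\eps_i\inr{X_i,x}\inr{X_i,y}$,
\begin{equation}\label{eq:tele}
B(v,v)=B(v_m,v_m)+\sum_{l=1}^mB(v_{l-1}-v_l,\,v_{l-1}+v_l).
\end{equation}
Here $v_m\in V_m$, $v_{l-1}+v_l\in V_l$, and $v_{l-1}-v_l$ belongs to the finite set $D_l=(T_l-T_{l-1})\cap V_l$. By \eqref{eq:incl}, $|B(v_m,v_m)|\leq4\Xi_m^2W^2$.

Fix $1\leq l\leq m$, so that $W<2\rho_l\sqrt N$, and condition on $X_1,\dots,X_N$. For $x\in V_l$ choose $\bar x\in\Xi_l\rho_l\mathcal B$ with $|\Gamma x-\bar x|\leq\Xi_lW$. Both $|\bar x|$ and $|\Gamma x|$ are at most $3\Xi_l\rho_l\sqrt N$. Hence for $x,y\in V_l$ the three sums
$$
B(x,y),\qquad\sum_i\eps_i\bar x_i\inr{X_i,y},\qquad\sum_i\eps_i\bar x_i\bar y_i
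$$
differ by at most $cE_l$, where $E_l=\Xi_l^2\rho_lW\sqrt N$.

For $x\in D_l$, put $S_x=\sup_{y\in V_l}|\sum\eps_i\bar x_i\bar y_i|$, and let $\cM$ be as in Lemma \ref{lem:mult} with $q_0=q_1=4$. Comparison with the second sum gives
$$
\E_\eps S_x\leq4\cM\|\bar x\|_4+cE_l\leq4\cM\Xi_l\rho_l\sqrt\lambda N^{1/4}+cE_l.
$$
Moreover, $S_x$ is a convex function of the signs, with Lipschitz constant at most $\sup_y\|\bar x\|_4\|\bar y\|_4\leq\Xi_l^2\rho_l^2\lambda\sqrt N$. Since $q+\log|D_l|\lesssim(w/\rho_l)^2$, fact (b) and the union bound yield
$$
\Bigl(\E_\eps\max_{x\in D_l}\sup_{y\in V_l}|B(x,y)|^q\Bigr)^{1/q}\lesssim\cM\Xi_l\rho_l\sqrt\lambda N^{1/4}+E_l.
$$
By Lemma \ref{lem:mult} with $r=2q$, \eqref{eq:incl} and the Cauchy--Schwarz inequality, the right-hand side has $L_q$ norm at most $c\rho_lW\sqrt N$. Summing over $l$ in \eqref{eq:tele} gives $\|\sup_{v\in V}|B(v,v)|\|_{L_q}\lesssim W^2+dW\sqrt N$, and \eqref{eq:moments} follows by symmetrization.
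\endproof

\subsection{Chevet's inequality}
After discarding a rare event, each step of the potential is subgaussian.

\begin{Lemma}\label{lem:mgf}
Let $\gamma=1/(2e^3c_0)$, let $X\in\cP_p$ be symmetric and let $2\leq r\leq p$. If $F$ is convex and $1$-Lipschitz and $M(F)\leq0$, there is a set $\mathcal G$ with $Pr(X\notin\mathcal G)\leq e^{-2r}$ such that $\tilde X=\gamma X1_{\mathcal G}(X)$ satisfies
$$
\E\exp(\theta F(\tilde X))\leq\exp(c\theta^2)\qquad\text{for all }\theta\geq0.
$$
\end{Lemma}

\proof Let $v_0$ be the subgradient of $F$ at $0$ of minimal norm, and put $F_0=F-\inr{v_0,\cdot}$. Then $F_0$ is convex and $2$-Lipschitz, $M(F_0)\leq0$, and $F_0\geq F_0(0)=-\Delta$ with $\Delta\geq0$. For $2\leq y\leq r$, Lemma \ref{lem:convex} with $u=e^3$ and Markov's inequality show that each of $F_0(\gamma X)$, $F_0(-\gamma X)$ and $|\inr{v_0,\gamma X}|$ exceeds $\sqrt y$ with probability at most $e^{-3y}$. Let $\mathcal G$ be the symmetric set on which all three are at most $\sqrt r$. Then $Pr(X\notin\mathcal G)\leq3e^{-3r}\leq e^{-2r}$. The variable $\inr{v_0,\tilde X}$ is symmetric, and both it and the positive part $\eta_+$ of $\eta=F_0(\tilde X)$ are subgaussian with an absolute constant.

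Since $2\tilde X$ is a symmetric member of $\cP_p$, convexity gives $\E\eta\leq(M(F_0)+F_0(0))/2\leq-\Delta/2$. Let $c_1$ be an absolute constant with $3\E\eta_+\leq c_1$. If $\Delta<4c_1$, set $\eta'=\eta$. Otherwise set $\eta'=\max\{\eta,-c_1\}$. In the latter case, Markov's inequality for $\eta+\Delta\geq0$ gives $Pr(\eta<-\Delta/4)\geq1/3$, so $\E\eta'\leq\E\eta_+-c_1/3\leq0$.

In both cases $\eta'\geq\eta$, $\E\eta'\leq0$, and $\eta'$ is subgaussian with an absolute constant. The claim follows from $F(\tilde X)\leq\eta'+\inr{v_0,\tilde X}$ and the Cauchy--Schwarz inequality.
\endproof

\noindent{\bf Proof of part (3).} By symmetrization we may assume that $X$ is symmetric. Normalize $d_2(V)=1$, put $r=4+\log N$, and let $\Xi$ be as in Theorem \ref{thm:structure}. Note that $N^{1/p}\leq e$ and $b_1\leq e\sqrt r$. We first show that for a fixed $a\in\R^N$ and $y\geq1$,
\begin{equation}\label{eq:fixed}
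Pr\Bigl(h_V\Bigl(\sum a_iX_i\Bigr)>c\,\Xi\,|a|\,(w_p(V)+\sqrt y)\Bigr)\leq2e^{-y}.
\end{equation}
Assume that $|a|=1$ and skip the indices with $a_i=0$. Put $\tau_i=1-\sum_{l\leq i}a_l^2$ and $z_0=0$. Given $z_{i-1}$, the function
$$
F_i(x)=\frac{\Phi_{\tau_i}(z_{i-1}+\kappa a_ix)-\Phi_{\tau_{i-1}}(z_{i-1})}{\kappa|a_i|}
$$
satisfies the assumptions of Lemma \ref{lem:mgf}. Let $\mathcal G_i$ and $\tilde X_i$ be given by that lemma; the construction is measurable in $z_{i-1}$. Set $z_i=z_{i-1}+\kappa a_i\tilde X_i$. Then
$$
h_V(z_N)\leq w_p(V)+\kappa\sum_i|a_i|F_i(\tilde X_i).
$$
By successive conditioning, the last sum has Laplace transform at most $\exp(c\theta^2)$ for $\theta\geq0$. Thus $h_V(z_N)\leq w_p(V)+c\sqrt y$ with probability at least $1-e^{-y}$.

Let $I=\{i:X_i\notin\mathcal G_i\}$. Since $Pr(|I|\geq k)\leq N^ke^{-2rk}\leq e^{-rk}$, we have $|I|\leq y/r$ with probability at least $1-e^{-y}$. In that case \eqref{eq:structure} gives
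$$
h_V\Bigl(\sum_{i\in I}a_iX_i\Bigr)\leq\Xi\bigl(ew_p(V)+\sqrt{|I|}\,b_1\bigr)\leq e\,\Xi\,(w_p(V)+\sqrt y).
$$
As $\sum a_iX_i=z_N/(\kappa\gamma)+\sum_{i\in I}a_iX_i$, this proves \eqref{eq:fixed}.

We may assume that $U$ is finite and contains $0$. Let $(U_s)$ be as in (c), and let $u\geq4$. Apply \eqref{eq:fixed} with $y=u2^s$ to all the differences between a point of $U_s$ and a point of $\bigcup_{s'<s}U_{s'}$, for every $s\geq1$. All these estimates hold simultaneously with probability at least $1-ce^{-u}$.

Given $a\in U$, put $\delta_s={\rm dist}(a,U_s)$ and $s_0=0$. As long as $\delta_{s_k}>0$, let $s_{k+1}$ be the first $s>s_k$ with $\delta_s\leq\delta_{s_k}/2$. The nearest points to $a$ in the sets $U_{s_k}$ form a chain from $0$ to $a$, whose $k$-th link has length at most $2\delta_{s_k}\leq4\delta_{s_{k+1}-1}$. Hence
$$
h_V\Bigl(\sum a_iX_i\Bigr)\lesssim\Xi\sum_k\delta_{s_k}\bigl(w_p(V)+\sqrt{u2^{s_{k+1}}}\bigr)\lesssim\Xi\bigl(d_2(U)w_p(V)+\sqrt u\,\ell_*(U)\bigr).
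$$
So the supremum over $a\in U$, divided by $\Xi$, has $L_2$ norm at most $c(d_2(U)w_p(V)+\ell_*(U))$. Since $\|\Xi\|_{L_2}\lesssim1$, the proof is complete.
\endproof

\section{Proof of Theorem \ref{thm:sharp}}
If $N\geq c_1w_p(V)^{2p/(p-2)}$ and $c_1\geq1$, then $N^{1/p}w_p(V)/\sqrt N\leq c_1^{-1/4}$. The first claim therefore follows from Theorem \ref{thm:main}(1) and Markov's inequality.

For the second, Lemma \ref{lem:pietsch} provides $Y\in\cP_p$ with $h_V(Y)\geq a=w_p(V)/20$ almost surely. Let $\eta$ be independent of $Y$, equal to $1$ and to $-1$ with probability $1/(2N)$ each, and to $0$ otherwise. Since $\|N^{1/p}\eta\|_{L_q}\leq1$ for $q\leq p$, the symmetric vector $Y'=N^{1/p}\eta Y/\sqrt2$ belongs to $\cP_p$, and its covariance $\Sigma$ is dominated by the identity. Let $G'$ be an independent centred gaussian vector with covariance $Id-\Sigma$. Then $X=Y'+G'$ is isotropic and $X/2\in\cP_p$.

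With probability at least $1-1/e$ some $\eta_i$ is nonzero. For the first such $i$, the symmetry of $G_i'$ gives $h_V(X_i)\geq h_V(Y_i')$ with conditional probability at least $1/2$. So with probability at least $0.3$,
$$
\cQ_N(V)\geq N^{2/p-1}a^2/2-1.
$$
This exceeds $1/2$ when $N<(a^2/3)^{p/(p-2)}$. As $p/(p-2)\leq2$, the claim follows.
\endproof

\section{Applications in Sparse Recovery}\label{sec:sparse}
Let $\Sigma_s$ be the set of unit vectors with at most $s$ nonzero coordinates. For an isotropic $X$, the inequality $\cQ_N(\Sigma_s)\leq\delta$ is the restricted isometry property of $N^{-1/2}\Gamma$ of order $s$. It is the usual hypothesis in the analysis of thresholding and greedy recovery algorithms \cite{FR}. To apply our results, it remains to compute $w_p$.

\begin{Lemma}\label{lem:examples}
If $V$ is invariant under permutations and sign changes of the coordinates, then $w_p(V)\lesssim n^{1/p}\ell_*(V)$. Also, for $1\leq s\leq n$,
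$$
w_p(\Sigma_s)\sim(n/s)^{1/p}\sqrt{s\min\{p,\log(en/s)\}}.
$$
\end{Lemma}

\proof Let $\nu$ be the uniform measure on the standard basis, and assume that $\|x\|_\nu\leq1$. Using the moment of order $\min\{p,\log(en/j)\}$, we get $x_j^*\leq en^{1/p}\sqrt{\log(en/j)}$. By the standard estimate $\E\sum_{j\leq k}G_j^*\gtrsim k\sqrt{\log(en/k)}$, it follows that $\sum_{j\leq k}x_j^*\lesssim n^{1/p}\sum_{j\leq k}\E G_j^*$ for every $k$. As $h_V(x)=\sup_{v\in V}\sum v_j^*x_j^*$, summation by parts and Jensen's inequality give $h_V(x)\lesssim n^{1/p}\ell_*(V)$. The first claim follows from \eqref{eq:geom}.

Let $q=\min\{p,\log(en/s)\}$ and $q'=\max\{q,2\}$. For the same $x$, H\"older's inequality gives $h_{\Sigma_s}(x)\leq\sqrt{sq'}(n/s)^{1/q'}\lesssim\sqrt{sq}(n/s)^{1/p}$, which is the upper estimate.

For the lower one, let $Y$ have independent symmetric coordinates, of absolute value $\sqrt q(n/s)^{1/q}$ with probability $s/n$ and $0$ otherwise. Then $\|Y_j\|_{L_r}=\sqrt q(n/s)^{1/q-1/r}$. This is at most $e\sqrt q$ for $q\leq r\leq p$, and at most $e^2\sqrt qe^{-q/r}\leq e^2\sqrt r$ for $1\leq r\leq q$. By \eqref{eq:indep}, $cY\in\cP_p$. With probability at least $1/2$, $Y$ has at least $s$ nonzero coordinates, so $\E h_{\Sigma_s}(Y)\gtrsim\sqrt{sq}(n/s)^{1/p}$.
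\endproof

\begin{Theorem}\label{thm:rip}
Let $X$ be isotropic, and assume that $\|\inr{X,t}\|_{L_q}\leq L\sqrt q$ for all $t\in S^{n-1}$ and $1\leq q\leq\max\{8,\log n\}$. Then \eqref{eq:gauss} holds for every $N$ and every bounded $V$ that is invariant under permutations and sign changes. If $0<\delta<1$ and
$$
N\geq cL^4\delta^{-2}s\log(en/s),
$$
then $\cQ_N(\Sigma_s)\leq\delta$ with probability at least $1-1/\min\{n,N\}$.
\end{Theorem}

\proof The first claim combines Theorem \ref{thm:main}(1) with Lemma \ref{lem:examples}, for $p=\max\{8,\log n\}$. For the second, use \eqref{eq:moments} with $\lambda\lesssim1$ and $4q=\min\{p,4+\log\min\{n,N\}\}$. Then $W^2\lesssim s\log(en/s)$. By Markov's inequality, $\cQ_N(\Sigma_s)$ exceeds $e^4$ times its $L_q$ norm with probability at most $e^{-4q}\leq1/\min\{n,N\}$.
\endproof

For example, the rows may be drawn from a spherical design of strength $\sim\log n$, scaled by $\sqrt n$, or may have $O(\log n)$-wise independent gaussian entries.

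The number of moments in Theorem \ref{thm:rip} is optimal at every sparsity level. By Theorem \ref{thm:sharp} and Lemma \ref{lem:examples}, for $p\geq4$ the worst-case number of rows needed for $\cQ_N(\Sigma_s)\leq1/2$ is equivalent to
$$
w_p(\Sigma_s)^{2p/(p-2)}\sim n^{2/(p-2)}\,s\,\min\{p,\log(en/s)\}.
$$
This is of the order of $s\log(en/s)$ if and only if $p\gtrsim\log n$.

\begin{Remark}
Low-rank recovery behaves differently. Let $V$ be the set of $m\times m$ matrices of rank one and Hilbert--Schmidt norm one, so that $h_V$ is the operator norm and $\ell_*(V)\sim\sqrt m$. Then $w_p(V)\sim m/\sqrt p$ for $2\leq p\leq m$, and the gaussian number of measurements requires $p\gtrsim m$ moments.

Indeed, let $\theta,\theta'$ be independent and uniform on $S^{m-1}$, and let $\mu_q=\|\theta_1\|_{L_q}^2$, so that $\mu_q\sim q/m$ for $1\leq q\leq m$. For every matrix $x$ and $q\geq2$,
$$
\mu_q\|x\|_{op}\leq\|\inr{x\theta,\theta'}\|_{L_q}\leq\mu_q\|x\|_{HS}.
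$$
The first inequality gives the upper estimate, by \eqref{eq:geom} with $\nu$ the law of $\theta\otimes\theta'$. The second shows that $c(m/\sqrt p)\,\theta\otimes\theta'\in\cP_p$, which gives the lower one.
\end{Remark}

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{AG} R. Adamczak, O. Gu\'edon, R. Lata{\l}a, A. E. Litvak, K. Oleszkiewicz, A. Pajor and N. Tomczak-Jaegermann. Moment estimates for convex measures. \emph{Electron. J. Probab.} 17, 2012.
\bibitem{BM} D. Bartl and S. Mendelson. Random embeddings with an almost Gaussian distortion. arXiv:2106.15173.
\bibitem{BLLMR} J. B{\l}asiok, P. Lopatto, K. Luh, J. Marcinek and S. Rao. An improved lower bound for sparse reconstruction from subsampled Walsh matrices. \emph{Discrete Analysis}, 2023.
\bibitem{Bur} D. L. Burkholder. Explorations in martingale theory and its applications. Lecture Notes in Math. 1464, Springer, 1991.
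\bibitem{BIK} W. Burstein, A. Iosevich and B. Krause. Fourier ratio and restricted isometry via entropic descent. arXiv:2609.22568.
\bibitem{Dir} S. Dirksen. Tail bounds via generic chaining. \emph{Electron. J. Probab.} 20, 2015.
\bibitem{FR} S. Foucart and H. Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.
\bibitem{Fu} S. Fu, H. Xu, Q. Zhang and D. Tao. Restricted eigenvalues beyond Gaussian width: threshold occupancy under heavy tails. arXiv:2609.03504.
\bibitem{GLPT} O. Gu\'edon, A. E. Litvak, A. Pajor and N. Tomczak-Jaegermann. On the interval of fluctuation of the singular values of random matrices. \emph{J. Eur. Math. Soc.} 19, 2017.
\bibitem{vH} R. van Handel. On the subgaussian comparison theorem. Preprint, 2025.
\bibitem{KM} B. Klartag and S. Mendelson. Empirical processes and random projections. \emph{J. Funct. Anal.} 225, 2005.
\bibitem{LN} R. Lata{\l}a and P. Nayar. Hadamard products and moments of random vectors. arXiv:1907.09812.
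\bibitem{LM} G. Lecu\'e and S. Mendelson. Sparse recovery under weak moment assumptions. \emph{J. Eur. Math. Soc.} 19, 2017.
\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{M} S. Mendelson. On multiplier processes under weak moment assumptions. arXiv:1601.06523.
\bibitem{M2} S. Mendelson. Upper bounds on product and multiplier empirical processes. \emph{Stochastic Process. Appl.} 126, 2016.
\bibitem{MPT} S. Mendelson, A. Pajor and N. Tomczak-Jaegermann. Reconstruction and subgaussian operators in asymptotic geometric analysis. \emph{Geom. Funct. Anal.} 17, 2007.
\bibitem{MP} S. Mendelson and G. Paouris. On the singular values of random matrices. \emph{J. Eur. Math. Soc.} 16, 2014.
\bibitem{Pie} A. Pietsch. Absolut $p$-summierende Abbildungen in normierten R\"aumen. \emph{Studia Math.} 28, 1967.
\bibitem{Tal} M. Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.
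\bibitem{Tik} K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{Zhao} J. Zhao. Small-ball marginals do not control restricted eigenvalues by Euclidean Gaussian width. arXiv:2609.11795.
\end{thebibliography}
\end{footnotesize}

\end{document}
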